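# The Optimal Rate for Estimating Log-Concave Densities and Their Entropy in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** How much do $n$ samples reveal about a log-concave density on $\mathbb R^d$ when $n$ is less than exponential in $d$? The classical rates are vacuous in this range, and fitting a Gaussian leaves a Kullback–Leibler error of order $d$. We show that the minimax error is $d/\log n$, up to a polylogarithmic factor in $d$, both for estimating the density and for estimating its entropy. In particular, the optimal error with $n=\exp(d^\alpha)$ samples is $d^{1-\alpha+o(1)}$ for every $\alpha\in(0,1)$. For uniform points in a convex body, we find the optimal trade-off between accuracy and sample size in estimating the volume radius, a problem raised by Eldan. The main tool is a coupling that places any log-concave law, in the convex order, between two nearby laws of low complexity.

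## 1 Introduction

Log-concavity is among the most studied shape constraints in statistics (Samworth, 2025). It covers Gaussians, many exponential families, and uniform laws on convex bodies, and it requires neither a parametric form nor smoothness.

**Estimation in fixed dimension:** For fixed $d\ge2$, the minimax rate in squared Hellinger distance is $n^{-2/(d+1)}$, up to logarithms (Kim and Samworth, 2016; Kur et al., 2019). This theory says little until $n$ is exponential in $d$, and that many samples are necessary for constant Hellinger error (Kur et al., 2019). For smaller samples, the informative losses are those that add across independent coordinates, such as the Kullback–Leibler (KL) divergence and the error in entropy. The best Gaussian approximation has error $O(d)$ in both, by the slicing theorem (Bobkov and Madiman, 2011; Klartag and Lehec, 2025). We know of no better published bound in this range.

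**Volume from random points:** The entropy of the uniform law on a convex body $K$ is $\log\operatorname{vol}(K)$. Answering a question of Lovász, Eldan (2011) showed that $\exp(d^c)$ uniform points cannot determine the volume within a factor $\exp(d^c)$, for some $c>0$. He then asked whether the volume radius $\operatorname{vol}(K)^{1/d}$ can be estimated.

**Our contributions:** We determine the optimal errors for these problems up to polylogarithmic factors.

- Theorem 1 constructs a log-concave density estimator and an entropy estimator, each with error $O(d\log^{17}d/\log n)$. No smoothness, strong convexity or support assumption is made.
- Theorem 2 shows that error $\Omega(d/\log n)$ is unavoidable in both problems for $d\le n\le e^{cd}$. The same holds for the log-volume of a convex body when $d\le n\le e^{c\sqrt d}$.

### 1.1 Related work

Sample complexity bounds for log-concave density estimation in general dimension are due to Diakonikolas et al. (2017), Carpenter et al. (2018) and Kur et al. (2019). Goyal and Rademacher (2009) proved superpolynomial lower bounds for learning convex bodies. Klivans et al. (2008) used Hermite expansions to learn convex sets under a known Gaussian measure.

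Our upper bound draws on several existing techniques.

- The coupling solves a damped Sinkhorn equation, of the kind used in unbalanced transport (Chizat et al., 2018). It is close in spirit to the moment measures of Cordero-Erausquin and Klartag (2015).
- We bound its Hessians by alternating the Brascamp–Lieb and Cramér–Rao inequalities. Chewi and Pooladian (2023) did this for entropic transport, and Wainwright (2026) for Gaussian noising.
- We use the heat-flow map of Kim and Milman (2012), whose first derivative was studied further by Mikulincer and Shenfeld (2023).
- Our bound on higher cumulants uses Appell polynomials, as in recent proofs of the KLS conjecture (Bizeul et al., 2026; Balasubramanian and Kasiviswanathan, 2026).
- Our candidate densities are Lipschitz versions of log-concave projections (Cule and Samworth, 2010; Dümbgen et al., 2011).

Our lower bound follows the scheme of Eldan (2011), who deletes Poisson caps from a ball and matches two radial profiles. Random caps also appear in Nazarov (2003). We use different caps and a change-of-measure argument, which give the sharp order.

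### 1.2 Structure of log-concave measures

Throughout, $c,C$ are positive universal constants, $d$ exceeds a universal constant, and $G\sim N(0,I_d)$. We write $h(f)=-\int f\log f$ and $D(f\|q)=\int f\log(f/q)$, and $W_1$ denotes the Wasserstein distance. A density is *isotropic* if it has mean $0$ and covariance $I$. It is *$\alpha$-strongly log-concave* ($\alpha$-SLC) if it equals $e^{-\alpha|x|^2/2}$ times a log-concave function.

**Covariance bounds:** An $\alpha$-SLC law satisfies the Poincaré inequality with constant $1/\alpha$, so its covariance is at most $I/\alpha$ (Brascamp and Lieb, 1976). If the negative log-density has a $\beta$-Lipschitz gradient on $\mathbb R^d$, then the Cramér–Rao inequality shows that the covariance is at least $I/\beta$.

**Higher derivatives:** For $g:\mathbb R^d\to\mathbb R^d$, let $\|\nabla^jg(x)\|$ be the operator norm of $\nabla^jg(x)$ as a map $(\mathbb R^d)^{\otimes j}\to\mathbb R^d$. This norm is submultiplicative in the chain rule, and $\|\nabla^jg\|_{\rm HS}^2\le d\,\|\nabla^jg\|^2$. Appendix C proves the following bound.

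**Lemma 1 (Derivatives of tilted means).** *Let $\nu$ be $\alpha$-SLC, and let $\mu(\theta)$ be the mean of the law proportional to $e^{\langle\theta,x\rangle}\nu(dx)$. Then $\|\nabla^j\mu(\theta)\|\le j!\,\alpha^{-(j+1)/2}$ for all $j\ge1$ and all $\theta$.*

**Published inputs:** We use three further facts about an isotropic log-concave vector $X$ with density $e^{-V}$.

- **(F1)** $\mathbb EV(X)\le\min V+d$ (Bobkov and Madiman, 2011).
- **(F2)** For every gauge $\|\cdot\|$, meaning a finite, nonnegative, convex and positively homogeneous function,
$$\frac{c}{\log d}\,\mathbb E\|G\|\le\mathbb E\|X\|\le C\log d\;\mathbb E\|G\|.$$
This is Corollary 1.6 of Bizeul and Klartag (2025). The upper bound originates with Eldan and Lehec (2014).
- **(F3)** For $s\ge C\log^2d$ and $G$ independent of $X$,
$$\mathbb P\big[\|\operatorname{cov}(X\mid X+\sqrt s\,G)\|_{\rm op}\ge2\big]\le e^{-s/C}.$$
This follows from Theorem 61 of Klartag and Lehec (2024).

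## 2 Statement of main results

### 2.1 Upper bounds

Call a density *roughly isotropic* if its mean has norm less than $1$ and its covariance satisfies $\frac12I\prec\Sigma\prec2I$. Let $\mathcal V$ be the class of convex, $d^2$-Lipschitz functions $V$ on $\mathbb R^d$ with $\int e^{-V}=1$.

**Theorem 1 (A small cover, and estimation).**

*(a) For each $\varepsilon\in[1/d,1/2]$ there is a finite set $\mathcal V_\varepsilon\subset\mathcal V$ with $\log\log|\mathcal V_\varepsilon|\le C\varepsilon^{-1}\log^{15}d$, such that every roughly isotropic log-concave density $f$ satisfies*
$$\min_{V\in\mathcal V_\varepsilon}D(f\,\|\,e^{-V})\le C\varepsilon d\log^2d.\tag{1}$$

*(b) Suppose that $C\log^{15}d\le\log n\le d$. There are estimators $\widehat f$ and $\widehat h$ based on $n$ independent samples, with $\widehat f$ a log-concave density, such that for every log-concave $f$, with probability at least $0.99$,*
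$$\max\big\{D(f\|\widehat f),\ |\widehat h-h(f)|\big\}\le\frac{Cd\log^{17}d}{\log n}.\tag{2}$$

Hard boundaries are the main obstacle. Heuristically, adding Gaussian noise of variance $\varepsilon$ makes a law describable by polynomials of degree about $1/\varepsilon$. However, it raises the entropy of a cube by order $d\sqrt\varepsilon$, which suggests the slower rate $d/\sqrt{\log n}$. Our noise shrinks near the boundary, and costs only about $d\varepsilon$.

### 2.2 Lower bounds

**Theorem 2 (Matching lower bounds).** *Suppose that $d\le n\le e^{cd}$, and consider arbitrary estimators based on $n$ independent samples.*

*(a) For every $\widehat h$ there is a log-concave $f$ such that $|\widehat h-h(f)|\ge cd/\log n$ with probability at least $1/4$.*

*(b) For every density estimator $\widehat f$ there is a log-concave $f$ such that $D(f\|\widehat f)\ge cd/\log n$ with probability at least $1/4$.*

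*(c) If $n\le e^{c\sqrt d}$, then $f$ in part (a) can be taken uniform on a convex body.*

#### 2.2.1 Some specific consequences

**Error per coordinate:** With $n=\exp(d^\alpha)$ and $\alpha\in(0,1)$, both minimax errors are $d^{1-\alpha+o(1)}$. Estimating the entropy to any fixed additive accuracy requires $e^{\Omega(d)}$ samples.

**Volume radius:** Applying the two theorems to uniform laws gives the following trade-off.

**Corollary 1.** *For $C/\sqrt d\le\delta\le1$, the volume radius of every convex body can be estimated within a factor $e^{\delta}$, with probability $0.99$, from $\exp(C\delta^{-1}\log^{17}d)$ uniform points. If also $\delta\le c/\log d$, then $\exp(c/\delta)$ points are necessary.*

#### 2.2.2 Some open questions and extensions

**Logarithmic factors:** We have not optimized the exponent $17$. The upper bound is informative only when $n$ is at least quasi-polynomial in $d$, and we do not determine the exact logarithmic order of the risk.

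**Computation:** Our estimators search a very large finite set. We do not give an algorithm that attains (2) in time polynomial in $n$.

## 3 Proofs

### 3.1 Proof of Theorem 1

The proof has three main steps.

1. *Coupling:* we construct a vector $Y$ that dominates $X\sim f$ in the convex order.
2. *Comparison:* we show that $Y$ can be encoded by a log-concave density at a cost only slightly above $h(f)$.
3. *Compression:* we show that $Y$ is close to a low-degree polynomial of a Gaussian.

In Lemmas 2–4, $f$ is an isotropic log-concave density with compact support, and $\varepsilon\in(0,1/2]$. Their proofs are in Appendix A.

#### 3.1.1 A martingale coupling

**Lemma 2 (Coupling).** *There is a pair $(X,Z)$ with $X\sim f$ such that $m(z):=\mathbb E[X\mid Z=z]$ has the following properties.*

*(a) The vector $Z$ has a smooth log-concave density $\pi$, with $\nabla\log\pi(z)=m(z)-z$. Moreover, $\mathbb EZ=0$ and $I\preceq\operatorname{cov}(Z)\preceq3I$.*

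*(b) We have $0\preceq\nabla m\preceq I$, and $\|\nabla^jm\|\le j!\,\varepsilon^{-(j-1)/2}$ for all $j\ge1$.*

*(c) The vector $Y:=(1-\varepsilon)m(Z)+\varepsilon Z$ satisfies $\mathbb E[Y\mid X]=X$.*

By Jensen's inequality, every convex $V$ therefore satisfies
$$\mathbb EV(m(Z))\le\mathbb EV(X)\le\mathbb EV(Y).\tag{3}$$
The two outer vectors differ only by $\varepsilon(Z-m(Z))$.

#### 3.1.2 Comparison and compression

The next lemma uses the left inequality in (3).

**Lemma 3 (Comparison).** *There is a convex, $Cd\log d$-Lipschitz function $V^*$ with $\int e^{-V^*}=1$ and*
$$\mathbb EV^*(Y)\le h(f)+4+C\varepsilon d\log^2d.$$

**Lemma 4 (Compression).** *There is a polynomial map $P:\mathbb R^d\to\mathbb R^d$ of degree at most $C\varepsilon^{-1}\log^{14}d$ such that $\mathbb E|P(G)|^2\le Cd$ and $W_1(P(G),Y)\le d^{-2}$.*

#### 3.1.3 Combining the pieces

**The cover:** Let $N$ be the degree bound of Lemma 4. Polynomial maps of degree at most $N$ form a space of dimension at most $d(d+1)^N$. Take a $d^{-2}$-net of the ball of radius $C\sqrt d$ in this space, in the norm $(\mathbb E|P(G)|^2)^{1/2}$. Its size can be taken at most $(Cd^{5/2})^{d(d+1)^N}$.

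For each net point $Q$, choose $V_Q\in\mathcal V$ with
$$\mathbb EV_Q(Q(G))\le\inf_{V\in\mathcal V}\mathbb EV(Q(G))+1.$$
The infimum is finite, because the Lipschitz and normalization conditions bound $V(0)$ from below. These functions form $\mathcal V_\varepsilon$, which has the claimed size.

Let $f$ be roughly isotropic with compact support. Apply Lemmas 2–4 to its isotropic affine image, and map $Y$, $V^*$ and $P$ back, adding the log-determinant to $V^*$. The affine map and its inverse are $\sqrt2$-Lipschitz. Hence $V^*\in\mathcal V$, and some net point $Q$ has $W_1(Q(G),Y)\le3d^{-2}$. The right inequality in (3) now gives
$$\mathbb EV_Q(X)\le\mathbb EV_Q(Y)\le\mathbb EV_Q(Q(G))+3\le\mathbb EV^*(Q(G))+4\le\mathbb EV^*(Y)+7.$$
Since $D(f\|e^{-V_Q})=\mathbb EV_Q(X)-h(f)$, Lemma 3 yields (1).

For general $f$, condition on a ball of radius $R$ and let $R\to\infty$. The mean, the covariance, the entropy and the finitely many expectations $\mathbb EV(X)$ all converge. So (1) passes to the limit.

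**The estimators:** Use half of the sample to center and whiten the data. Log-concave marginals have bounded kurtosis. By affine equivariance and Chebyshev's inequality, the transformed density is roughly isotropic with probability at least $0.999$. Both losses are affine invariant once the log-determinant is added to $\widehat h$, so we work in the new coordinates.

Choose $\varepsilon=C'\log^{15}d/\log n$, with $C'$ such that $\log|\mathcal V_\varepsilon|\le\sqrt n$. The assumptions on $n$ ensure that $\varepsilon\in[1/d,1/2]$. Let $\widehat V\in\mathcal V_\varepsilon$ minimize the empirical mean of $V$ on the second half of the sample. Let $\widehat h$ be the minimum value, and put $\widehat f=e^{-\widehat V}$.

For $V\in\mathcal V$ we have $|V(X)-V(0)|\le d^2|X|$. By Borell's lemma, this variable has sub-exponential norm at most $Cd^{5/2}$. Bernstein's inequality and a union bound show that, with probability at least $0.999$, every empirical mean is within $Cd^{5/2}n^{-1/4}\le1$ of its expectation.

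Let $\Delta$ denote the left side of (1). On this event, $D(f\|\widehat f)\le\Delta+2$ and $-1\le\widehat h-h(f)\le\Delta+1$. This proves (2). ∎

### 3.2 Proof of Theorem 2

Let $\bar\Phi$ be the standard Gaussian tail function, and set
$$T=60\log n,\qquad\beta=8T,\qquad\Lambda=\frac d{4\beta},\qquad r_0=1-\frac1\beta,\qquad M=\frac{\Lambda}{\bar\Phi(\sqrt T)}.$$
By taking $c$ small, we may assume that $\Lambda$ exceeds any given constant. For $i\in\{0,1\}$ and $r\in[r_0,1]$, define $\lambda_i$ and $g_i$ by
$$\lambda_i(r)=\Lambda\big(e^{-\beta(1-r)}+i/e\big)=M\,\bar\Phi\big(g_i(r)/r\big).\tag{4}$$
For $r<r_0$, put $g_i(r)=g_i(r_0)$ and $\lambda_i(r)=M\bar\Phi(g_i(r)/r)$.

Let $\Pi$ be a Poisson process on $\mathbb R^d$ with intensity $\nu=M\cdot N(0,I)$, and let $B$ be the unit ball. Define
$$K_i=\{x\in B:\ \langle a,x\rangle\le g_i(|x|)\text{ for all }a\in\Pi\}.$$
A point $x\in B$ lies in $K_i$ with probability $e^{-\lambda_i(|x|)}$. Put $v_i=\mathbb E\operatorname{vol}(K_i)$, and let $p_i(x)=e^{-\lambda_i(|x|)}/v_i$ on $B$. Appendix B proves the following lemma.

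**Lemma 5 (Hidden caps).** *For $i\in\{0,1\}$, the following hold.*

*(a) The set $K_i$ is a convex body, and $p_i$ gives mass at most $e^{-2\Lambda}$ to $\{|x|<r_0\}$. The density $p_0$ is log-concave.*

*(b) If $K_i$ is drawn first, the joint law of $n+1$ uniform points in it is within total variation $0.01$ of $p_i^{\otimes(n+1)}$.*

*(c) We have $\mathbb P[\operatorname{vol}(K_i)>e^5v_i]\le0.01$ and $\mathbb P[\operatorname{vol}(K_i)<v_i/e]\le0.02$.*

**Entropy:** Since $\lambda_0\ge\Lambda/e$ on $[r_0,1]$,
$$h(p_0)=\log v_0+\mathbb E_{p_0}\lambda_0(|X|)\ge\log v_0+\Lambda/3.$$
So $\log\operatorname{vol}(K_0)<h(p_0)-\Lambda/4$ with probability at least $0.99$.

Suppose that $\widehat h$ has error below $\Lambda/8$ with probability above $3/4$ for every $f$. The event $\{\widehat h\ge h(p_0)-\Lambda/8\}$ then has probability above $3/4$ under $p_0$, and at most $0.26$ for points from $K_0$. This contradicts Lemma 5(b).

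**Density:** Suppose that $D(f\|\widehat f)\le\Lambda/400$ with probability above $3/4$ for every $f$. Compute $\widehat f$ from the first $n$ points, and let $S=\log(\widehat f/p_0)(X_{n+1})$. Under $p_0$, Markov's inequality gives $\mathbb P[S\ge5]\le e^{-5}$.

Now let $f$ be uniform on $K_0$. The positive part of $\log(f/\widehat f)(X_{n+1})$ has conditional mean at most $D(f\|\widehat f)+1$. Hence this logarithm is at most $\Lambda/20+20$ with probability at least $0.7$. By Lemma 5, with probability at least $0.97$,
$$\log(f/p_0)(X_{n+1})=\lambda_0(|X_{n+1}|)+\log\frac{v_0}{\operatorname{vol}(K_0)}\ge\frac\Lambda e-5.$$
So $S\ge5$ with probability at least $0.67$, again contradicting Lemma 5(b).

**Volume:** On $[r_0,1]$ the difference $\lambda_1-\lambda_0$ equals the constant $\Lambda/e$. Thus $p_0$ and $p_1$ agree conditionally on $\{|x|\ge r_0\}$, and $v_0\ge e^{\Lambda/e}v_1/2$.

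When $n\le e^{c\sqrt d}$, we have $2ne^{-2\Lambda}\le0.01$. The samples from $K_0$ and from $K_1$ are then within total variation $0.03$ of each other. By Lemma 5(c), outside events of probability $0.02$,
$$\log\operatorname{vol}(K_0)\ge\log v_0-1\qquad\text{and}\qquad\log\operatorname{vol}(K_1)\le\log v_0-\Lambda/e+6.$$
These bounds differ by more than $\Lambda/4$, so the same testing argument applies. Finally, $\Lambda=d/(1920\log n)$, which proves all three claims. ∎

## 4 Discussion

With fewer than exponentially many samples, the optimal error per coordinate for a log-concave density is $1/\log n$, up to polylogarithmic factors. Caps that are individually too small to be observed can hide this much entropy. The martingale coupling shows that all remaining structure, including hard boundaries, has a short enough description to be learned.

The coupling requires no regularity of $f$, and it yields a contraction from a smooth log-concave law. It may therefore be useful in other approximation problems for convex bodies. Computing it efficiently from samples would be a natural step toward a practical estimator.

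## Appendix A: Auxiliary results for Theorem 1

### A.1 Proof of Lemma 2

Let $f$ be supported in the ball of radius $R$. Let $\mathcal C$ be the set of convex functions $\phi$ with $\phi(0)=0$, $|\nabla\phi|\le R$, and $1$-Lipschitz gradient. This set is convex, and it is compact for locally uniform convergence. For $\phi\in\mathcal C$, define
$$b(z)=\frac{1-\varepsilon}{\varepsilon}\phi(z)+\frac{|z|^2}2,\qquad a(x)=\log\int e^{\langle x,z\rangle/\varepsilon-b(z)}\,dz,$$
$$(\mathcal T\phi)(z)=\varepsilon\log\int e^{\langle x,z\rangle/\varepsilon-a(x)}f(x)\,dx-\text{const},$$
where the constant makes $(\mathcal T\phi)(0)=0$. Consider the probability densities
$$r_x(z)=e^{\langle x,z\rangle/\varepsilon-b(z)-a(x)}\qquad\text{and}\qquad f_z(x)\propto e^{\langle x,z\rangle/\varepsilon-a(x)}f(x).$$

**Existence of a fixed point:** The gradient of $b$ is Lipschitz with constant $(1-\varepsilon)/\varepsilon+1=1/\varepsilon$. By Cramér–Rao, $\operatorname{cov}(r_x)\succeq\varepsilon I$. Hence $\nabla^2a=\operatorname{cov}(r_x)/\varepsilon^2\succeq I/\varepsilon$, and $f_z$ is $(1/\varepsilon)$-SLC.

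The gradient of $\mathcal T\phi$ is the mean of $f_z$, so it has norm at most $R$. Its Hessian is $\operatorname{cov}(f_z)/\varepsilon$, which lies between $0$ and $I$ by Brascamp–Lieb. Thus $\mathcal T$ maps $\mathcal C$ into itself. It is continuous by dominated convergence. The Schauder–Tychonoff theorem gives a fixed point $\phi$, which is smooth because $\mathcal T\phi$ is.

**Properties of the coupling:** Give $(X,Z)$ the density $f(x)r_x(z)$. The law of $X$ given $Z=z$ is $f_z$, so $m=\nabla\phi$ and $0\preceq\nabla m\preceq I$. Lemma 1, with $\alpha=1/\varepsilon$ and $\theta=z/\varepsilon$, completes part (b).

The identity $\int\nabla_zr_x\,dz=0$ reads $\mathbb E[\varepsilon\nabla b(Z)\mid X]=X$. Since $\varepsilon\nabla b(Z)=Y$, this is part (c).

Finally, $\pi\propto e^{\phi/\varepsilon-b}=e^{\phi-|z|^2/2}$. Its negative log-Hessian $I-\nabla m$ lies between $0$ and $I$. So $\pi$ is log-concave, and $\operatorname{cov}(Z)\succeq I$. Integration by parts gives $\mathbb EZ=\mathbb Em(Z)=0$. For a unit vector $u$, it also gives
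$$\sigma^2:=\mathbb E\langle u,Z\rangle^2=1+\mathbb E\langle u,Z\rangle\langle u,m(Z)\rangle\le1+\sigma.$$
Hence $\sigma^2\le3$. ∎

### A.2 Proof of Lemma 3

Write $f=e^{-V}$ with $V$ lower semicontinuous, and let $\psi=V-\min V$. By (F1) and Jensen's inequality, $\psi(0)\le\mathbb E\psi(X)\le d$. The convex set $K=\{\psi\le2d\}$ therefore contains the origin in its interior. Let $\|\cdot\|$ be its gauge.

**Gauge estimates:** If $1<s<\|x\|$, then $2d<\psi(x/s)\le\psi(x)/s+d$. Hence $\|x\|\le1+\psi(x)/d$ for all $x$, and $\mathbb E\|X\|\le2$. By (F2), $\mathbb E\|G\|\le C\log d$.

Let $\Sigma=\operatorname{cov}(Z)$. Since $\Sigma\preceq3I$, Jensen's inequality gives $\mathbb E\|\Sigma^{1/2}G\|\le\sqrt3\,\mathbb E\|G\|$. Applying (F2) to $-X$, and to $\Sigma^{-1/2}Z$ with the gauge $\|\Sigma^{1/2}\cdot\|$, we obtain
$$\mathbb E\|Z-m(Z)\|\le\mathbb E\|Z\|+\mathbb E\|{-X}\|\le C\log^2d.\tag{5}$$
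For a unit vector $u$, we also have $\mathbb E\|G\|\ge\mathbb E\|\langle G,u\rangle u\|\ge\|u\|/\sqrt{2\pi}$. Thus $\|x\|\le C|x|\log d$.

**A Lipschitz envelope:** Define
$$\psi_*(x)=\inf_y\{\psi(y)+4d\,\|x-y\|\}.$$
This function is convex and $Cd\log d$-Lipschitz. Put $s_j=(j+1)/d$ for integers $j\ge0$. If $j/d\le\|x-y\|<s_j$, then $(x-y)/s_j\in K$, and convexity gives
$$\psi\big(x/(1+s_j)\big)\le\psi(y)+2(j+1).$$
It follows that $e^{-\psi_*(x)}\le\sum_{j\ge0}e^{2-2j}e^{-\psi(x/(1+s_j))}$. Since $(1+s_j)^d\le e^{j+1}$, integration yields
$$\int e^{-\psi_*}\le e^4\int e^{-\psi}=e^{4+\min V}.$$

Set $V^*=\psi_*+\log\int e^{-\psi_*}$. Taking $y=m(Z)$ in the infimum, we get
$$\mathbb EV^*(Y)\le\mathbb EV(m(Z))+4+4d\varepsilon\,\mathbb E\|Z-m(Z)\|.$$
The claim follows from (3) and (5). ∎

### A.3 Proof of Lemma 4

We express $Y$, up to a small error, as a smooth function of $G$. We then truncate the Hermite expansion of that function. Set
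$$k=\lceil8\log d\rceil,\qquad\rho=\sqrt{3/\varepsilon},\qquad s_1=d^8.$$
Let $Z'=\Sigma^{-1/2}Z$, which is isotropic and log-concave, and write $Y=F(Z')$. Let $p_s$ be the density of $Z'+\sqrt s\,G$, and let $v_s=\nabla\log p_s$. By Lemma 2,
$$\|\nabla^jF\|\le3\,j!\,\rho^{j-1}\qquad\text{and}\qquad\|\nabla^jv_0\|\le3\,j!\,\rho^{j-1}\qquad\text{for }j\ge1.\tag{6}$$

**Step 1: Derivatives of the smoothed scores.** Tweedie's formula gives $v_s(y)=(\mathbb E[Z'\mid y]-y)/s$, where we condition on $Z'+\sqrt s\,G=y$. This conditional law is $(1/s)$-SLC. By Brascamp–Lieb and Lemma 1,
$$\nabla v_s=\frac{\operatorname{cov}(Z'\mid y)}{s^2}-\frac Is\preceq0,\qquad\|\nabla^jv_s\|\le j!\,s^{-(j+1)/2}\quad(j\ge2).\tag{7}$$

For $s\le s_*:=1/(24k^2)$ we need a different bound. Let $\theta_j(s)=\sup_y\|\nabla^jv_s(y)\|$ for $j\ge1$. These functions are bounded on $[0,s_*]$. Indeed, differentiating $\log p_s(y)=\log\mathbb E\,p_0(y+\sqrt s\,G)$ expresses $\nabla^jv_s$ through joint cumulants of derivatives of $\log p_0$ under the conditional law. Derivatives of order at least two are bounded by (6). The first derivative is Lipschitz, so it has bounded centered moments under an SLC law.

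The heat equation gives $\partial_sv=\frac12\Delta v+(v\cdot\nabla)v$. Differentiating $j$ times shows that $(\partial_s-\frac12\Delta-v\cdot\nabla)\nabla^jv$ has norm at most $\sum_{i=1}^j\binom ji\theta_i\theta_{j-i+1}$. Itô's formula along the diffusion with the Lipschitz drift $v$ then yields
$$\theta_j(s)\le\theta_j(0)+\int_0^s\sum_{i=1}^j\binom ji\theta_i(r)\,\theta_{j-i+1}(r)\,dr.$$
As long as $\theta_i\le6\,i!\,\rho^{i-1}$ for all $i\le k$, the integrand is at most $36k^2j!\,\rho^{j-1}$. The right side, which is continuous in $s$, is then at most $4.5\,j!\,\rho^{j-1}$. So the bound $\theta_j\le6\,j!\,\rho^{j-1}$ holds throughout $[0,s_*]$, for all $j\le k$.

Put $\omega(s)=\sqrt{1+s}$, $H=2/s_*$ and $\bar\rho=\sqrt H\rho$. Combining the two ranges of $s$ gives
$$\|\nabla^jv_s\|\le j!\,H\,\bar\rho^{\,j-1}\,\omega(s)^{-(j+1)}\qquad\text{for }2\le j\le k\text{ and }s\ge0.\tag{8}$$

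**Step 2: The flow.** For $w\in\mathbb R^d$, solve $\partial_su_s=-\frac12v_s(u_s)$ backward from $u_{s_1}(w)=\sqrt{s_1}\,w$. This flow transports $p_{s_1}$ to $p_s$. If $\gamma$ is the density of $\sqrt{s_1}\,G$, then Jensen's inequality gives
$$\frac{p_{s_1}(y)}{\gamma(y)}=\mathbb E\exp\Big(\frac{\langle y,Z'\rangle}{s_1}-\frac{|Z'|^2}{2s_1}\Big)\ge e^{-\eta},\qquad\eta=\frac d{2s_1}.$$
Thus $u_s(G)$ has density at most $e^\eta p_s\le2p_s$. In particular, the density $\tilde p$ of $u_0(G)$ satisfies $\int|\tilde p-p_0|\le2\eta$. By Cauchy–Schwarz,
$$W_1(u_0(G),Z')\le\int|z|\,|\tilde p-p_0|\,dz\le\sqrt{6d\eta}.$$
So the map $\Psi=F\circ u_0$ satisfies
$$W_1(\Psi(G),Y)\le Cd^{-3}\qquad\text{and}\qquad\mathbb E|\Psi(G)|^2\le2\,\mathbb E|Y|^2\le Cd.\tag{9}$$

**Step 3: Contraction of the flow.** Define
$$\mathcal E(w)=\exp\Big\{\frac12\int_0^{s_1}\Big(\lambda_{\max}\big(\nabla v_s(u_s)\big)+\frac1{1+s}\Big)_+ds\Big\}.$$
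The linearized flow from time $s$ back to time $s'\le s$ has norm at most $\mathcal E\,\omega(s')/\omega(s)$.

By (7), the integrand is always at most $1/(1+s)$. It is at most $2/s^2$ outside the event $A_s$ that the conditional covariance at $u_s(G)$ has norm at least $2$. Let $s_0=C'\log^2d$. By (F3) and Step 2, $\mathbb P(A_s)\le2e^{-s_0/C}$ for $s\ge s_0$. Apply Jensen's inequality to the probability measure proportional to $ds/(1+s)$ on $[s_0,s_1]$. For $C'$ large enough, this gives
$$\mathbb E\exp\Big\{2k\int_{s_0}^{s_1}\frac{\mathbf 1_{A_s}}{1+s}\,ds\Big\}\le1+2(1+s_1)^{2k}e^{-s_0/C}\le2.$$
Consequently,
$$\mathbb E\,\mathcal E(G)^{4k}\le(C\log d)^{4k}.\tag{10}$$

**Step 4: Higher derivatives of the flow.** Fix $w$, and let
$$\xi_j=\sup_{0\le s\le s_1}\frac{\|\nabla^ju_s(w)\|}{j!\,\omega(s)}.$$
Then $\xi_1\le\mathcal E$. For $2\le j\le k$, we have $\nabla^ju_{s_1}=0$. Faà di Bruno's formula, variation of constants and (8) give
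$$\xi_j\le\Gamma\sum_{i\ge2}\bar\rho^{\,i-1}\sum_{\substack{j_1+\dots+j_i=j\\ j_1,\dots,j_i\ge1}}\xi_{j_1}\cdots\xi_{j_i},\qquad\Gamma=\mathcal EH\log(1+s_1).$$
Here the powers of $\omega$ combine to $\omega^{-1}\omega^{-(i+1)}\omega^i=1/(1+s)$, whose integral is $\log(1+s_1)$.

Let $x=1/(8\Gamma\bar\rho\,\mathcal E)$ and $S_j=\sum_{i\le j}\xi_ix^i$. As long as $\bar\rho S_{j-1}<1$, the recursion implies
$$S_j\le\mathcal Ex+\frac{\Gamma\bar\rho\,S_{j-1}^2}{1-\bar\rho\,S_{j-1}}.$$
By induction, $S_j\le2\mathcal Ex=1/(4\Gamma\bar\rho)$ for all $j\le k$. Composing with $F$ and using (6), we find
$$\frac{\|\nabla^k\Psi\|\,x^k}{k!}\le3\sum_{i\ge1}\rho^{\,i-1}S_k^{\,i}\le1.$$
Hence $\|\nabla^k\Psi\|\le k!\,\big(8\,\mathcal E^2H^{3/2}\rho\log(1+s_1)\big)^k$. Together with (10), this gives
$$\mathbb E\|\nabla^k\Psi(G)\|_{\rm HS}^2\le d\,L^k,\qquad L=C\varepsilon^{-1}\log^{14}d.$$

**Step 5: Hermite truncation.** Since $\mathcal E\le\omega(s_1)$, the derivatives of $\Psi$ of orders $1,\dots,k$ are bounded. Its Hermite components $\Psi_j$ therefore satisfy
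$$\mathbb E\|\nabla^k\Psi(G)\|_{\rm HS}^2=\sum_jj(j-1)\cdots(j-k+1)\,\mathbb E|\Psi_j(G)|^2.$$
Let $P$ be the sum of the components of degree at most $k+\lceil eL\rceil$. Then $\mathbb E|\Psi(G)-P(G)|^2\le de^{-k}\le d^{-7}$. The lemma now follows from (9). ∎

## Appendix B: Proof of Lemma 5

We drop the index $i$. Let $\ell=-\log\bar\Phi$. This function is convex and increasing, and $u\le\ell'(u)\le u+1/u$ for $u>0$.

**Part (a):** On $[r_0,1]$, put $\tau(r)=g(r)/r=\ell^{-1}(\log M-\log\lambda(r))$. There, $\lambda$ is increasing and log-convex, with
$$\Lambda/e\le\lambda\le2\Lambda\qquad\text{and}\qquad\lambda'/\lambda\ge\beta/2.$$
Hence $\tau$ is decreasing and concave. Also $|\ell(\tau)-\ell(\sqrt T)|\le1$, which gives $|\tau^2-T|\le2$. It follows that
$$\tau\ell'(\tau)\le T+3\le r\lambda'/\lambda.\tag{11}$$
Therefore
$$g'=\tau-\frac{r\lambda'}{\lambda\,\ell'(\tau)}\le0\qquad\text{and}\qquad g''=2\tau'+r\tau''\le0.$$
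The extension of $g$ by a constant is thus positive, concave and nonincreasing on $[0,1]$. So $x\mapsto g(|x|)$ is concave on $B$. Since $\Pi$ is almost surely finite, $K$ is a convex body.

On all of $[0,1]$ we have $0\le\lambda\le2\Lambda$. Hence $p(|x|<r_0)\le r_0^de^{2\Lambda}\le e^{-2\Lambda}$.

On $(0,r_0]$, the derivative $\lambda'$ is proportional to $u^2e^{-u^2/2}$ with $u=g(r_0)/r\ge\sqrt2$. So it increases with $r$. By (11), the left derivative of $\lambda$ at $r_0$ is at most the right derivative. Thus $\lambda$ is convex and increasing on $[0,1]$, and $p$ is log-concave.

**Part (b):** Let $N=n+1$ and $A_x=\{a:\langle a,x\rangle>g(|x|)\}$, so that $\nu(A_x)=\lambda(|x|)$. We compare two laws for $(\Pi,X_1,\dots,X_N)$.

- Under $\mathbb P$, draw $\Pi$, and then draw the points uniformly from $K$.
- Under $\mathbb Q$, draw the points independently from $p$, and then draw $\Pi$ conditioned to avoid $U=\bigcup_jA_{X_j}$.

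Both laws are supported on the event that all the points lie in $K$. On this event,
$$\frac{d\mathbb Q}{d\mathbb P}=\Big(\frac{\operatorname{vol}(K)}v\Big)^N\exp\Big\{\nu(U)-\sum_j\nu(A_{X_j})\Big\}\le\Big(\frac{\operatorname{vol}(K)}v\Big)^N.\tag{12}$$
Given the points, $y\in B$ lies in $K$ with $\mathbb Q$-probability
$$e^{-\nu(A_y\setminus U)}\le e^{-\lambda(|y|)}\prod_je^{\nu(A_y\cap A_{X_j})}.$$
By Jensen's inequality and independence,
$$D(\mathbb Q\|\mathbb P)\le N\log\mathbb E_{\mathbb Q}\frac{\operatorname{vol}(K)}v\le N^2\sup_{y\in B}\,\log\mathbb E_{X\sim p}\,e^{\nu(A_X\cap A_y)}.$$

Suppose first that the angle between $x$ and $y$ is at least $\pi/3$. Every $a\in A_x\cap A_y$ then has inner product at least $2\tau(1)$ with $x/|x|+y/|y|$, a vector of norm at most $\sqrt3$. Therefore
$$\nu(A_x\cap A_y)\le M\bar\Phi\big(2\tau(1)/\sqrt3\big)\le2\Lambda e^{-\tau(1)^2/6}\le n^{-9}.$$
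By spherical symmetry, the angle is smaller than $\pi/3$ with probability at most $e^{-d/8}$. In that case we use $\nu(A_x\cap A_y)\le2\Lambda\le d/16$. Altogether,
$$D(\mathbb Q\|\mathbb P)\le N^2\big(n^{-9}+e^{-d/16}\big)\le10^{-4}.$$
Pinsker's inequality shows that $\mathbb P$ and $\mathbb Q$ are within total variation $0.01$. This proves part (b).

**Part (c):** The first bound is Markov's inequality. For the second, (12) gives $\mathbb Q[\operatorname{vol}(K)<v/e]\le e^{-N}$, and passing from $\mathbb Q$ to $\mathbb P$ adds at most $0.01$. ∎

## Appendix C: Proof of Lemma 1

Tilting preserves the $\alpha$-SLC property, so it suffices to take $\theta=0$. Let $X\sim\nu$. For a symmetric tensor $S$ of order $j$, define the Appell polynomial
$$P_S(x)=\Big\langle S,\ \nabla_\theta^j\,\frac{e^{\langle\theta,x\rangle}}{\mathbb Ee^{\langle\theta,X\rangle}}\Big|_{\theta=0}\Big\rangle.$$
For $j\ge1$ we have $\mathbb EP_S(X)=0$ and $\partial_iP_S=jP_{S_i}$, where $S_i$ is the contraction of $S$ with the $i$th basis vector. The Poincaré inequality gives
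$$\mathbb EP_S(X)^2\le\alpha^{-1}j^2\sum_i\mathbb EP_{S_i}(X)^2.$$
By induction, $\mathbb EP_S(X)^2\le(j!)^2\alpha^{-j}\|S\|_{\rm HS}^2$. For a unit vector $u$, we conclude that
$$\langle u,\nabla^j\mu(0)[S]\rangle=\operatorname{cov}\big(\langle u,X\rangle,P_S(X)\big)\le j!\,\alpha^{-(j+1)/2}\,\|S\|_{\rm HS}.$$
Symmetrizing a tensor does not increase its norm, so the claim follows. ∎
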